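\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}

\title{Great circle links and expansive homeomorphisms of simply connected manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that infinitely many closed simply connected four-manifolds admit expansive homeomorphisms. The examples are branched covers of a product of two pillowcases. The branch locus has singular points that are cones on a two-bridge link, which lifts to a great circle link.
\end{abstract}

\section{Introduction}

A homeomorphism $f$ of a compact metric space is {\it expansive} if there is an $\epsilon>0$ such that any two distinct points $p,p'$ satisfy $d(f^np,f^np')>\epsilon$ for some $n\in\Z$. This does not depend on the metric. Anosov diffeomorphisms are expansive, and so are pseudo-Anosov maps of closed surfaces. Whether a simply connected closed manifold can carry an Anosov diffeomorphism is an old open problem; see \cite{GH}. Its topological form is the following.

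\begin{question}\label{mainq}
Is there a closed simply connected manifold of positive dimension that admits an expansive homeomorphism?
\end{question}

The earlier results point towards a negative answer. O'Brien and Reddy \cite{OR} found expansive homeomorphisms on all closed orientable surfaces of positive genus, but Hiraide \cite{Hiraide} and Lewowicz \cite{Lewowicz} proved that there are none on $S^2$. In dimension at least three, an expansive homeomorphism whose topologically hyperbolic periodic points are dense, one of them having codimension one, can only exist on a torus. This is due to Vieitez \cite{Vieitez} in dimension three and to Artigue, Brum and Potrie \cite{ABP} in general. There are expansive diffeomorphisms of manifolds that are not aspherical \cite{FR}, but all the earlier examples on closed manifolds that we know of have infinite fundamental group.

Two recent constructions come close. Farb and Looijenga \cite{FL} built diffeomorphisms of pseudo-Anosov type on the K3 manifold. These are modeled on linear maps of $T^4/\pm1$, which are not expansive. Martelli \cite{Martelli} built a pseudo-Anosov homeomorphism of a branched cover of a flat four-orbifold. That cover has five non-manifold points, which lie over cones on the figure-eight knot.

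Here we answer Question \ref{mainq} affirmatively.

\vskip .1 in
{\bf Theorem \ref{main}} {\it There are infinitely many homotopy types of closed simply connected smooth four-manifolds that admit an expansive homeomorphism with dense periodic points.}
\vskip .1 in

Taking products gives simply connected examples in every dimension divisible by four. Our maps are piecewise linear rather than smooth, and the manifolds are not spheres.

We start from a linear map of $P\times P$, where $P=T^2/\pm1$ is the pillowcase. Expansiveness fails along eight spheres, where the cone angle is $\pi$, so we must branch along all of them. Branching to a constant order along each sphere would make the fundamental group infinite. Instead we first branch along two invariant tori tangent to the eight spheres. This splits each sphere into four, and we then branch to orders $2$ and $3$ in a checkerboard pattern.

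The link of each tangency is a two-bridge link. Walsh \cite{Walsh} proved that two-bridge links are virtually fibered by observing that they lift to links of great circles, and that great circles are transverse to a pencil of hemispheres. Both observations have counterparts in section \ref{local}. A projection that lifts to such a pencil gives the local generators with which we compute the fundamental group. The coordinates in which we check expansiveness are those of a great circle cover. The manifolds are built in section \ref{construction}, their fundamental group is computed in section \ref{group}, and their dynamics is treated in section \ref{expansive}. Section \ref{questions} lists some questions.

Three ideas are borrowed. Lifting a linear map of a torus to a branched cover goes back to \cite{OR}, and in dimension four we follow \cite{Martelli}. Campana \cite{Campana} used fibers whose components have coprime multiplicities, all greater than one, to construct simply connected complex surfaces. The use of nodes to make meridians commute is due to Zariski; see \cite{Nori}.

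\section{Great circle links and a local model}\label{local}

Let $\mathcal T\subset\C^2$ be the union of the line $y=0$ and the parabola $y=\xi^2$. It is the cone on the $(2,4)$ torus link, which is the two-bridge link with fraction $1/4$. In the double cover $y=Y^2$, it lifts to the three lines $Y=0$ and $Y=\pm\xi$, the cone on a great circle link. Walsh's dihedral cover is given by
\begin{equation}\label{dihedral}
A^2=2(\xi+Y),\qquad B^2=2(\xi-Y).
\end{equation}
There $\mathcal T$ lifts to the four lines $A=0$, $B=0$ and $A=\pm B$.

In a punctured plane, a {\it lasso} is a loop that runs straight from the origin to a puncture, goes around it once, and returns.

\begin{lemma}\label{localgroup}
Base the group $\pi_1(\C^2-\mathcal T)$ at $(0,\rho)$, where $\rho>0$. Let $a,a'$ be the lassos to $\xi=\pm\sqrt\rho$ in the plane $y=\rho$, and let $n$ be the loop $\{\xi=0,\ |y|=\rho\}$. These three elements generate, and conjugation by $n$ exchanges $a$ and $a'$. Modulo the relation $a^2=1$, the elements $\nu=na$ and $a\nu a=an$ are commuting meridians of the line, and
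$$\nu\,(a\nu a)^{-1}=a'a .$$
\end{lemma}

\begin{proof}
The lines $Y=\pm\xi$ are transverse to the pencil around $Y=0$. Hence $y:\C^2-\mathcal T\to\C^*$ is a fibration with twice-punctured planes as fibers. Its monodromy is the half turn about $\xi=0$. This gives the generators and the action of $n$.

Push $n$ into a plane $\xi=\xi_0$ with $\xi_0>0$ small. It bounds a disk that meets each of the two curves once. The meridian of the parabola reached along the real axis is $a$. So $n$ is the product, in some order, of $a$ and a meridian of the line. Therefore the conjugate elements $na^{-1}$ and $a^{-1}n$ are meridians of the line. Finally, $n^2$ is central, so when $a^2=1$ we have $(na)(an)=n^2=(an)(na)$ and $(na)(an)^{-1}=nan^{-1}a=a'a$.
\end{proof}

For $m\geq2$, let $E_m$ be the plane $\C$ with the flat coordinate $z^{m/2}$, defined up to sign. This is a cone of angle $m\pi$. The {\it $s$-length} and {\it $u$-length} of a path are the total variations of the real and imaginary parts of the flat coordinate. In a product of two cones we add the lengths in the factors.

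We need one more model. In the double cover $w^2=\xi^2-y$, the line $y=0$ splits into the curves $\xi+w=0$ and $\xi-w=0$. Let $V\cong\C^2$ be the further cover
$$\alpha^2=\xi+w,\qquad v^3=\xi-w .$$
We measure $s$-length and $u$-length on $V$ with the flat coordinates $(\xi,\pm Y)$. The two numbers $\alpha\pm v^{3/2}$ are solutions $A,B$ of (\ref{dihedral}). Thus
$$V=\left\{(\{A,B\},v)\ :\ A,B\in E_4,\ \ (A-B)^2=4v^3\right\},$$
where $\{A,B\}$ is an unordered pair. Up to bounded factors, the two lengths can also be measured with the flat coordinates $A^2$ and $B^2$.

\begin{definition}
Two points are {\it inseparable} if they can be joined by paths of arbitrarily small $s$-length, and also by paths of arbitrarily small $u$-length.
\end{definition}

\begin{lemma}\label{models}
In $V$, and in $E_m\times E_{m'}$ for $m,m'\geq2$, inseparable points are equal.
\end{lemma}

\begin{proof}
Collapse each component of each level set of $|\mathrm{Re}\,z^{m/2}|$ to a point. This gives a map $\pi_s$ from $E_m$ to a tree made of $m$ rays, and the $s$-length of a path bounds the distance between the images of its ends. The imaginary part gives a map $\pi_u$ in the same way. The preimage of a small ball under either map is contractible. Since $m\geq2$, the $2m$ quadrants of $E_m$ map to different pairs of rays, and $(\pi_s,\pi_u)$ is injective. This proves the lemma for products.

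Now let $(\{A,B\},v)$ and $(\{A',B'\},v')$ be inseparable in $V$. Then
$$\{\pi_uA,\pi_uB\}=\{\pi_uA',\pi_uB'\},\qquad \{\pi_sA,\pi_sB\}=\{\pi_sA',\pi_sB'\}.$$
Suppose that $\pi_uA\neq\pi_uB$. The preimages $O,O'$ of small balls about these two points are disjoint and contractible. So $v$ has three single-valued branches on $O\times O'$, and a path of small $u$-length stays on one of them. Therefore $v'$ is obtained from $v$ by continuation as $A$ and $B$ move inside their fibers of $\pi_u$. The same statement holds for $\pi_s$.

Assume first that $\{A,B\}=\{A',B'\}$. If $A=B$, then $v=v'=0$. Otherwise $\pi_u$ or $\pi_s$ takes different values at $A$ and $B$, and the previous paragraph gives $v=v'$.

Assume now that $\{A,B\}\neq\{A',B'\}$. By the injectivity of $(\pi_s,\pi_u)$, we can choose the names so that
$$\pi_uA'=\pi_uA\ \neq\ \pi_uB=\pi_uB',\qquad \pi_sB'=\pi_sA\ \neq\ \pi_sB=\pi_sA'.$$
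Join $A$ to $A'$ and $B$ to $B'$ by arcs in fibers of $\pi_u$. Join $A'$ to $B$ and $B'$ to $A$ by arcs in fibers of $\pi_s$. Opposite arcs lie in different fibers, and adjacent arcs meet only at their common end. So the four arcs form a Jordan curve. Continuation along the first two arcs takes $v$ to $v'$, and continuation along the last two takes $v'$ to $v$.

On the other hand, the combined motion exchanges $A$ and $B$ along complementary halves of a Jordan curve. It is a half twist, so $(A-B)^2$ winds once around the origin. Hence $v\neq0$ is multiplied by $e^{\pm2\pi i/3}$, which is a contradiction.
\end{proof}

\section{Branched covers of a product of pillowcases}\label{construction}

\begin{theorem}\label{main}
There are infinitely many homotopy types of closed simply connected smooth four-manifolds that admit an expansive homeomorphism with dense periodic points.
\end{theorem}

The proof occupies this section and the next two.

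Let $T=\R^2/2\Z^2$ and $P=T/\pm1$, and write $[X]$ for the image of $X\in\R^2$ in $P$. The four {\it corners} of $P$ are
$$b_1=[(0,0)],\quad b_2=[(1,1)],\quad b_3=[(1,0)],\quad b_4=[(0,1)].$$
Put $Q=P\times P$. We call the spheres $\{b_i\}\times P$ the {\it vertical mirrors} and the spheres $P\times\{b_i\}$ the {\it horizontal mirrors}.

For $c\in T$ with $2c\neq0$, let
$$C(c)=\{([X],[X+c]):X\in T\}.$$
Identify $\R^2$ with $\C$, so that $Q=\mathbb P^1\times\mathbb P^1$. The map $X\mapsto([X],[X+c])$ is an embedding because $2c\neq0$. So $C(c)$ is a smooth curve of bidegree $(2,2)$. It meets each mirror in one point, which lies on no other mirror. Near that point the curve and the mirror form a copy of $\mathcal T$.

Let $\Phi=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. Since $\Phi^3\equiv I \pmod 4$, the map $\Phi^3$ fixes every point of $\frac12\Z^2/2\Z^2$. Let $L=\Phi^{3k}$, where $k$ will be large. Put $c_1=(\frac12,\frac12)$ and $c_2=(\frac32,\frac12)$, and define
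$$C_1=C(c_1),\qquad C_2=(L^{-1}\times\mathrm{id})\,C(c_2)=\{([X],[LX+c_2]):X\in T\}.$$
Both tori are invariant under $\Phi^3\times\Phi^3$. They touch each mirror at different points, because $c_1\pm c_2\neq0$ in $T$. They meet each other transversely, because $L\pm I$ is invertible. We call their intersection points {\it nodes}.

Let $S(c)$ be the double cover of $Q$ branched along $C(c)$. The homeomorphism $L^{-1}\times\mathrm{id}$ preserves each mirror, so it gives a double cover $S_2$ branched along $C_2$. We also write $S_1=S(c_1)$. In each of these covers, the preimage of a mirror $K$ consists of two spheres $K^+$ and $K^-$ that cross once. We orient meridians by the complex orientations of the two factors of $Q$.

\begin{lemma}\label{relations}
The labels $K^\pm$ can be chosen in $S_1$ and $S_2$ with the following property. Let $K$ and $K'$ be two mirrors that cross. Then there is an integer-valued function $e$ on the sixteen labels with
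$$e(K^+)-e(K^-)=\pm1,\qquad e(K'^+)-e(K'^-)=0,$$
such that for $i=1,2$ some homomorphism $e_i$, from the fundamental group of the complement of the sixteen spheres in $S_i$ to $\Z$, takes the value $e$ on their meridians.
\end{lemma}

\begin{proof}
We first work in $S(c)$. By symmetry we may assume that $K$ is vertical. Projection to the first factor makes $S(c)$ a conic bundle over $\mathbb P^1$ whose singular fibers are the four pairs of spheres over the vertical mirrors. So $S(c)$ is rational, its Picard group is $\Z^6$, and the sixteen spheres have self-intersection $-1$.

Let $F$ and $F'$ be the classes of the vertical and horizontal fibers. For a mirror $I$, put $r_I=I^+-I^-$. This class has square $-4$ and is orthogonal to $F$ and $F'$. The four classes $r_I$ with $I$ vertical are pairwise orthogonal, so they form a rational basis of $\langle F,F'\rangle^\perp$. If $I$ is vertical and $J$ is horizontal, then $r_I\cdot r_J=2h_{IJ}$ with $h_{IJ}=\pm1$. Therefore
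$$r_J=-\tfrac12\sum_I h_{IJ}\,r_I .$$

Choose two horizontal mirrors $J,J'$ other than $K'$. Since $r_J\cdot r_{J'}=0$, the product $h_{IJ}h_{IJ'}$ takes each sign exactly twice. Let $\eta=h_{KJ}h_{KJ'}$, and let $I$ be the other vertical mirror that gives this sign. Then
$$r_J+\eta\,r_{J'}+h_{KJ}\,r_K+h_{IJ}\,r_I=0 .$$
We have $\pm r_K=2K^\pm-F$, and similarly for the other three terms. Dividing by two, we see that the divisor
$$J^++J'^{\,\eta}+K^{h_{KJ}}+I^{h_{IJ}}-(K^++K^-)-(J^++J^-)$$
is principal. Let $e$ record its coefficients. The winding number of a rational function with this divisor is the required homomorphism.

The function $e$ depends only on the signs $h_{IJ}$. Move $c$ from $c_1$ to $c_2$ along a path on which $2c\neq0$, and carry the labels along. The signs are intersection numbers, so they do not change. Finally, transfer the labels from $S(c_2)$ to $S_2$ by $L^{-1}\times\mathrm{id}$, which preserves the orientations of both factors.
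\end{proof}

Let $Z=S_1\times_QS_2$. This is a closed four-manifold, since $C_1$ and $C_2$ are transverse. Over each mirror $K$ it contains four spheres $K^{\epsilon_1\epsilon_2}$. The union $D$ of these $32$ spheres has normal crossings.

\begin{definition}
The {\it weight} of $K^{\epsilon_1\epsilon_2}$, and of any of its meridians, is $3$ if $\epsilon_1=\epsilon_2$ and is $2$ otherwise. Let $H=\pi_1(Z-D)$. We write $\Gamma$ for the quotient of $H$ by the relations $\mu^{m}=1$, where $\mu$ is a meridian of $D$ and $m$ is its weight.
\end{definition}

The two spheres that cross over a point of tangency have different weights.

\begin{lemma}\label{inject}
At a crossing of $D$ with weights $m$ and $m'$, the two meridians generate a subgroup $\Z/m\times\Z/m'$ of $\Gamma$.
\end{lemma}

\begin{proof}
Take $e$ as in Lemma \ref{relations}, and put $\Delta_I=e(I^+)-e(I^-)$ for each mirror $I$. Pull $e_1$ and $e_2$ back to $H$. The homomorphism $e_1-e_2$ vanishes on the meridians of weight $3$, and equals $\pm\Delta_I$ on the meridians of weight $2$ over $I$. So modulo $2$ it is defined on $\Gamma$.

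Let $\bar e_2$ be $e_2$ composed with the deck involution of $S_2$. Then $e_1-\bar e_2$ vanishes on the meridians of weight $2$, and equals $\pm\Delta_I$ on the meridians of weight $3$ over $I$. So modulo $3$ it is defined on $\Gamma$.

It follows that the order of every meridian in $\Gamma$ equals its weight. This settles the case $m\neq m'$. If $m=m'$, the two spheres lie over two mirrors that cross. By Lemma \ref{relations}, each of the two meridians is then detected by a homomorphism $\Gamma\to\Z/m$ that kills the other.
\end{proof}

\section{The fundamental group}\label{group}

\begin{theorem}\label{finite}
If $k$ is large, then $\Gamma$ is a finite abelian group.
\end{theorem}

Let $U$ be the complement in $Q$ of the mirrors and of $C_1\cup C_2$. Let $G$ be the quotient of $\pi_1(U)$ by the squares of the meridians of $C_1$ and $C_2$. The two double covers define a {\it parity} homomorphism $G\to(\Z/2)^2$, whose kernel is $H$. Conjugation by a meridian of $C_1$ or $C_2$ changes the weight of every meridian of $D$. In particular it does not act on $\Gamma$. So we will always conjugate in $G$ first and pass to $\Gamma$ afterwards.

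The fiber $\{[c_1]\}\times P$ passes through four points of tangency, one at each corner. More precisely, over the point $[c_1+\xi]$ the two tori consist of the points $[Y]$ with
\begin{equation}\label{sheets}
\begin{aligned}
C_1:&\quad Y=p\pm\xi, && p\in\Z^2,\ \ p_1+p_2\text{ even},\\
C_2:&\quad Y=p\pm L\xi, && p\in\Z^2,\ \ p_1+p_2\text{ odd}.
\end{aligned}
\end{equation}
Thus $C_1$ is tangent to the mirrors at $b_1,b_2$, and $C_2$ at $b_3,b_4$.

Take the base point in this fiber, at the center of the square $[0,1]^2$, and join it to the corners by straight paths. Lemma \ref{localgroup} gives elements $a_i,a_i',n_i$ of $G$ at the corner $b_i$. Put
$$N_i=\langle a_i,a_i'\rangle,\qquad \nu_i=n_ia_i,\qquad \delta_i=a_i'a_i .$$
Since $n_i$ normalizes $N_i$, the group $N_i$ does not depend on the direction from which we approach $b_i$. After exchanging the indices $3$ and $4$ if necessary,
\begin{equation}\label{product}
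n_1n_3n_2n_4=1 .
\end{equation}

\begin{lemma}\label{commute}
If $k$ is large, then $N_i$ commutes with $N_j$ for $i\in\{1,2\}$ and $j\in\{3,4\}$.
\end{lemma}

\begin{proof}
The corners $b_i$ and $b_j$ are the ends of a side of the square, which runs from $b$ to $b'=b+e$. Write $e=e_s+e_u$, where $e_s$ is contracted by $\Phi$ and $e_u$ is expanded. The product of the two eigencoordinates of $p\in\Z^2$ is a constant multiple of $p_2^2+p_1p_2-p_1^2$. This integer is nonzero for $p\neq0$, and is $\pm1$ for $p=e$. So for some $\eta>0$, the only lattice points in the parallelogram
$$\{\sigma e_s+\tau e_u:\ |\sigma|,|\tau|\leq1+\eta\}$$
are $0$ and $\pm e$. Let $z=b+e_s$, and let $\ell$ be the path $[b,z]\cup[z,b']$. It is homotopic to the side $[b,b']$ in the complement of the lattice. So we may compare $N_i$ and $N_j$ by transporting them along $\ell$.

Let $\lambda>1$ be the large eigenvalue of $L$. Let $\Omega$ be the set of vectors
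$$\xi=\sigma e_s+\lambda^{-1}\tau e_u,\qquad |\sigma|,|\tau|\leq1+\eta,$$
and use $(\sigma,\tau)$ as coordinates on it. Note that $L\xi=\lambda^{-1}\sigma e_s+\tau e_u$. As $k\to\infty$, the sets $\Omega$ and $L\Omega$ converge to the segments $[-1-\eta,1+\eta]\,e_s$ and $[-1-\eta,1+\eta]\,e_u$. The direction of $e_s$ is irrational, so $c_1+\Omega$ misses $\Z^2$ for large $k$.

By (\ref{sheets}) and the choice of $\eta$, there is therefore a neighborhood $O$ of $\ell$, independent of $k$, with the following property. For large $k$, the preimage of $Q-U$ under the map $\Omega\times O\to Q$, $(\xi,Y)\mapsto([c_1+\xi],[Y])$, consists only of
$$Y=b,\qquad Y=b',\qquad Y=b\pm\xi,\qquad Y=b'\pm L\xi .$$
We follow the punctures in the slices $\Omega\times\{Y\}$.

Let $Y=b+\theta e_s$ with $0<\theta\leq1$. The punctures of $C_1$ are at $(\pm\theta,0)$, and any punctures of $C_2$ have $|\tau|=1$. So the lassos to the first two are undisturbed as $\theta$ grows. It follows that $N_i$ is generated by the lassos to $(\pm1,0)$ in the slice $Y=z$. In the same way, $N_j$ is generated by the lassos to $(0,\pm1)$ in that slice.

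Now let $\xi_*$ be one of the two points
$$\frac{(1,1)}{1+\lambda^{-1}},\qquad \frac{(1,-1)}{1-\lambda^{-1}} .$$
They satisfy $b+\xi_*=b'-L\xi_*$ and $b+\xi_*=b'+L\xi_*$ respectively. Move $Y$ along the segment from $z$ to $b+\xi_*$, which lies in $O$ for large $k$. The four punctures move linearly. Those of $C_1$ go from $\pm(1,0)$ to $\pm\xi_*$. Those of $C_2$ go to $\pm\xi_*$ as well, starting from $\pm(0,1)$ in the first case and from $\pm(0,-1)$ in the second.

The punctures lie on four different rays until the last moment, when they meet in pairs at two nodes. So the lassos remain lassos, and in the limit each pair has a common tail. The two meridians at a node commute. The two choices of $\xi_*$ give all four of the required relations.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
Put $R=\langle N_1,N_2\rangle$ and $R'=\langle N_3,N_4\rangle$. These groups commute by Lemma \ref{commute}. The group $R$ is generated by four involutions of parity $(1,0)$, and $R'$ by four involutions of parity $(0,1)$. Put
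$$t=a_1a_2,\qquad \gamma=a_1\delta_2a_1=t\delta_2^{-1}t^{-1},\qquad t'=a_3a_4,\qquad \gamma'=a_3\delta_4a_3 .$$
Then $R\cap H$ is generated by $\delta_1,\gamma,t$, and $R'\cap H$ by $\delta_3,\gamma',t'$. Let $\bar R$ and $\bar R'$ be their images in $\Gamma$.

For $g\in G$, Lemma \ref{localgroup} expresses $g\delta_ig^{-1}$ as the ratio of $g\nu_ig^{-1}$ and a commuting meridian of the other weight. Since $2$ and $3$ are coprime, in $\Gamma$ we have
\begin{equation}\label{power}
(g\delta_ig^{-1})^6=1,\qquad g\nu_ig^{-1}=(g\delta_ig^{-1})^{\kappa}.
\end{equation}
Here $\kappa=3$ if $g\nu_ig^{-1}$ has weight $2$, and $\kappa=-2$ if it has weight $3$.

We claim that $\bar R$ and $\bar R'$ generate $\Gamma$. The projection of $U$ to the first factor is a fiber bundle over the complement of finitely many points, and removing the fibers over those points does not shrink the image of the fundamental group. So the image $\Lambda\subset G$ of the fundamental group of a generic fiber is normal, and $G/\Lambda$ is generated by meridians of the vertical mirrors. Since $\Lambda$ contains meridians of $C_1$ and $C_2$, we have $H/(\Lambda\cap H)=G/\Lambda$. A meridian of weight $2$ is conjugate by an element of $\Lambda$ to one of weight $3$, and conversely. So the quotient of $\Gamma$ by the image of $\Lambda\cap H$ is generated by elements with $\mu^2=\mu^3=1$, and is trivial. That is, $\Lambda\cap H$ maps onto $\Gamma$.

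Taking the generic fiber close to $\{[c_1]\}\times P$, we see that $\Lambda$ lies in the group generated by $RR'$ and the $\nu_i$. An element of this group that lies in $H$ is a product of conjugates $g\nu_i^{\pm1}g^{-1}$ with $g\in RR'$, followed by an element of $(R\cap H)(R'\cap H)$. By (\ref{power}), each of these conjugates maps to $\bar R$ or to $\bar R'$. This proves the claim.

Next we rewrite (\ref{product}) as
\begin{equation}\label{rewritten}
\nu_1\cdot(a_1\nu_3a_1)\cdot(a_1a_3\nu_2a_3a_1)\cdot(a_1a_2a_3\nu_4a_3a_2a_1)\cdot tt'=1 .
\end{equation}
By (\ref{power}), this gives a relation in $\Gamma$ of the form
$$\left(\delta_1^{\kappa_1}\gamma^{\kappa_2}t\right)\left(\delta_3^{\kappa_3}\gamma'^{\,\kappa_4}t'\right)=1,\qquad \kappa_i\in\{3,-2\}.$$
The first factor lies in $\bar R\cap\bar R'$, so it is central in $\bar R$.

Now conjugate (\ref{rewritten}) by $a_3$ before passing to $\Gamma$. This fixes the elements of $R$, preserves $R'$, and changes all four weights. So $\delta_1^{\kappa_1'}\gamma^{\kappa_2'}t$ is also central in $\bar R$, where $\{\kappa_i,\kappa_i'\}=\{3,-2\}$. Comparing the two, we get $\delta_1^{\pm5}=\gamma^{\pm5}$ modulo the center. As $\delta_1^6=\gamma^6=1$, both $\gamma$ and $t$ are powers of $\delta_1$ modulo the center. A group that is cyclic modulo its center is abelian, so $\bar R$ is abelian. Conjugating by $a_1$ instead shows that $\bar R'$ is abelian. Hence $\Gamma$ is abelian.

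Finally, the generators $\delta_1,\gamma,\delta_3,\gamma'$ have finite order. By (\ref{rewritten}), so does $tt'$. By the conjugate of (\ref{rewritten}) under $a_1$, so does $t^{-1}t'$. Thus all six generators have finite order, and $\Gamma$ is finite.
\end{proof}

Fix a large $k$. Let $M\to Z$ be the cover branched along $D$ that corresponds to the kernel of $H\to\Gamma$. It is finite by Theorem \ref{finite}. By Lemma \ref{inject}, it has the local form $(z_1,z_2)\mapsto(z_1^m,z_2^{m'})$ at a crossing of weights $m,m'$. So $M$ is a closed four-manifold. The kernel of $H\to\Gamma$ is generated by the meridians of the preimage of $D$, so $M$ is simply connected. It is triangulated, being a branched cover of a polyhedron along a subpolyhedron, and every triangulated four-manifold is smoothable.

\section{Expansiveness}\label{expansive}

The homeomorphism $\Phi^3\times\Phi^3$ preserves $U$. Since $\pi_1(U)$ has finitely many subgroups of each finite index, some power of it lifts to the cover of $U$ contained in $M$. The lift extends over the branch locus to a homeomorphism $f$ of $M$.

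\begin{theorem}\label{exp}
The homeomorphism $f$ is expansive.
\end{theorem}

\begin{proof}
Let $X,Y$ be flat coordinates on the two factors of $Q$, with stable and unstable components $X^s,X^u,Y^s,Y^u$. For $t\in\R$, let $d_t$ be the path metric on $M$ defined by
$$g_t=e^{2t}\left((dX^u)^2+(dY^u)^2\right)+e^{-2t}\left((dX^s)^2+(dY^s)^2\right).$$
Then $f^*g_t=g_{t+t_0}$ for some $t_0>0$, and $d_t\leq e^{|t-t'|}d_{t'}$.

Let $M^2$ be the preimage of $Q-U$, and let $M^0$ be the preimage of the nodes, the tangencies and the crossings of mirrors. Put $M^4=M$. Every point of $M$ has a neighborhood isomorphic to a neighborhood of the apex in one of finitely many cones, by a map that preserves all the metrics $g_t$. After a linear change of flat coordinates that respects the stable and unstable directions, these cones are as follows.
\begin{itemize}
\item Away from $M^2$ the cone is $E_2\times E_2$.
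\item Over a generic point of $C_i$ it is $E_2\times E_4$, and over a node it is $E_4\times E_4$.
\item Over a generic point of a mirror it is $E_2\times E_m$, and over a crossing of mirrors it is $E_m\times E_{m'}$, where $m,m'\in\{2,3\}$ are the weights.
\item Over a point of tangency it is $V$.
\end{itemize}
So Lemma \ref{models} applies to each of them. Because of this conical structure, there is a constant $r>0$ with the following property. If $z\in M^j-M^{j-2}$, then the identification with the cone at $z$ holds on the $d_0$-ball of radius $r\min\{1,d_0(z,M^{j-2})\}$. For $j=0$ we read this as radius $r$.

Suppose that $f$ is not expansive. Then there are points $p_n\neq p_n'$ such that
$$\epsilon_n=\sup_{t\in\R}d_t(p_n,p_n')\longrightarrow0 .$$
After applying a power of $f$ to each pair, we may assume that $d_0(p_n,p_n')\geq\frac12e^{-t_0}\epsilon_n$. Pass to a subsequence so that each ratio $d_0(p_n,M^j)/\epsilon_n$ is bounded or tends to infinity. Take the least $j$ for which it is bounded, and let $z_n$ be a point of $M^j$ nearest to $p_n$. There are balls about $z_n$, of radii $r_n$ with $r_n/\epsilon_n\to\infty$, that are identified with balls about the apex of a cone. We may assume that the cone is the same for all $n$.

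Dilate by $1/\epsilon_n$ and pass to a further subsequence. The points $p_n,p_n'$ converge to distinct points $p,p'$ of the cone. For fixed $t$, a $d_t$-geodesic from $p_n$ to $p_n'$ has $g_0$-length at most $e^{|t|}\epsilon_n$, so it lies in the ball when $n$ is large. Therefore $d_t(p,p')\leq1$ in the cone, for every $t$. Letting $t\to+\infty$ gives paths from $p$ to $p'$ of arbitrarily small $u$-length, and letting $t\to-\infty$ gives paths of arbitrarily small $s$-length. This contradicts Lemma \ref{models}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We have shown that $M$ is closed, smoothable and simply connected, and that $f$ is expansive. The periodic points of $\Phi^3\times\Phi^3$ are dense in $Q$. The map $M\to Q$ is open and finite-to-one, so their preimages are dense and periodic.

It remains to vary $k$. Let $N$ be the number of nodes. Each solution of $(L-I)X=c_1-c_2$ in $T$ gives a node, so $N\geq|\det(L-I)|$, which tends to infinity with $k$. Counting preimages gives
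$$\chi(Z)=4(4+N)+2(-2N)+N=16+N .$$
The set $D$ consists of $32$ spheres with a number of crossings that does not depend on $k$. So $\chi(M)/|\Gamma|$ differs from $\chi(Z)$ by a bounded amount. Hence $\chi(M)\to\infty$, and infinitely many homotopy types occur.
\end{proof}

{\bf Remark:} The two tori play different roles at each corner. One of them makes the meridian $\nu_i$ a power of $\delta_i$ in $\Gamma$. The other commutes with $\delta_i$ but exchanges the weights. The proof of Theorem \ref{finite} depends on having both.

\section{Further Questions}\label{questions}

Products of the manifolds $M$ only have dimensions divisible by four, and they have large Betti numbers.

\begin{question}
In which dimensions is there a closed simply connected manifold with an expansive homeomorphism? Does any sphere $S^n$ with $n\geq3$ admit one?
\end{question}

The stable and unstable foliations of $f$ have singularities with three and four prongs. So our construction says nothing about Anosov diffeomorphisms, but there is an intermediate problem.

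\begin{question}
Is $f$ topologically conjugate to a diffeomorphism?
\end{question}

Lemma \ref{models} concerns one cover of the cone on one two-bridge link, and Martelli's example is built on the figure-eight knot. For any two-bridge link, the dihedral action on $\R^4$ preserves two orthogonal planes, so stable and unstable lengths are defined on every branched cover of the cone.

\begin{question}
For which branched covers of the cone on a two-bridge link are inseparable points equal, and which of these covers are manifolds?
\end{question}

\begin{thebibliography}{ABP09}

\bibitem[ABP09]{ABP}
A.~Artigue, J.~Brum and R.~Potrie.
Local product structure for expansive homeomorphisms.
{\em Topology Appl.}, 156:674--685, 2009.

\bibitem[Cam05]{Campana}
F.~Campana.
Fibres multiples sur les surfaces: aspects g\'eom\'etriques, hyperboliques et arithm\'etiques.
{\em Manuscripta Math.}, 117:429--461, 2005.

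\bibitem[FL]{FL}
B.~Farb and E.~Looijenga.
Entropy-minimizing diffeomorphisms of pseudo-Anosov type on K3 surfaces.
Preprint.

\bibitem[FR76]{FR}
J.~Franks and C.~Robinson.
A quasi-Anosov diffeomorphism that is not Anosov.
{\em Trans. Amer. Math. Soc.}, 223:267--278, 1976.

\bibitem[GR14]{GH}
A.~Gogolev and F.~Rodriguez Hertz.
Manifolds with higher homotopy which do not support Anosov diffeomorphisms.
{\em Bull. Lond. Math. Soc.}, 46:349--366, 2014.

\bibitem[Hir90]{Hiraide}
K.~Hiraide.
Expansive homeomorphisms of compact surfaces are pseudo-Anosov.
{\em Osaka J. Math.}, 27:117--162, 1990.

\bibitem[Lew89]{Lewowicz}
J.~Lewowicz.
Expansive homeomorphisms of surfaces.
{\em Bol. Soc. Brasil. Mat.}, 20:113--133, 1989.

\bibitem[Mar25]{Martelli}
B.~Martelli.
A 4-dimensional pseudo-Anosov homeomorphism.
arXiv:2511.10530, 2025.

\bibitem[Nor83]{Nori}
M.~V. Nori.
Zariski's conjecture and related problems.
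{\em Ann. Sci. \'Ecole Norm. Sup. (4)}, 16:305--344, 1983.

\bibitem[OR70]{OR}
T.~O'Brien and W.~Reddy.
Each compact orientable surface of positive genus admits an expansive homeomorphism.
{\em Pacific J. Math.}, 35:737--741, 1970.

\bibitem[Vie96]{Vieitez}
J.~L. Vieitez.
Expansive homeomorphisms and hyperbolic diffeomorphisms on 3-manifolds.
{\em Ergodic Theory Dynam. Systems}, 16:591--622, 1996.

\bibitem[Wal05]{Walsh}
G.~S. Walsh.
Great circle links and virtually fibered knots.
{\em Topology}, 44:947--958, 2005.

\end{thebibliography}

\end{document}
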